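\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

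\begin{document}

\title{Patterns of consecutive totients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two positive even integers occur infinitely often as two
successive gaps between values of Euler's function. In particular, the bound
154 of Ford and Konyagin may be replaced by 2, and infinitely often three
consecutive even numbers are all totients. We also prove that every finite
sequence of positive multiples of 8, or of 12, occurs infinitely often as a
sequence of successive gaps, and that the upper Banach density of the totients,
which cannot exceed $1/4$, is at least $5/24$. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let $v_1<v_2<\cdots$ be the totients, the values of Euler's function $\phi$, and
write $\cV$ for the set they form. We ask which patterns occur infinitely often
among consecutive totients. As 1 is the only odd totient, every gap after the
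first is even.

Let $\cD$ consist of those $d\ge1$ such that $v,v+d\in\cV$ for infinitely many
$v$. Ford and Konyagin \cite{FK} deduced from the work on prime gaps in
\cite{May,Pol} that $\min\cD\le154$. They also showed that $\cD$ contains every
positive even number if the Generalized Elliott--Halberstam Conjecture holds;
see \cite{Chu} for further remarks. For primes, the bound 246 of \cite{Pol} has
recently been lowered to 240 in \cite{St}, and 182 is announced in \cite{182}.
We determine $\cD$ unconditionally. We can also make the totients consecutive,
and prescribe two gaps at once.

\begin{thm}\label{two}
Let $d_1,d_2$ be positive even integers. Then
\[
v_{n+1}-v_n=d_1,\qquad v_{n+2}-v_{n+1}=d_2
\]
for infinitely many $n$. In particular $\cD=\{2,4,6,\ldots\}$, and there are
infinitely many $v$ with $v,v+2,v+4\in\cV$.
\end{thm}

The same statement for three gaps would give infinitely many pairs of odd prime
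powers with $\phi(p^a)-\phi(q^b)=4$, a problem of twin prime type. Many longer
patterns are nevertheless within reach.

\begin{thm}\label{long}
Let $d_1,\ldots,d_k$ be positive integers satisfying one of the following:
\begin{enumerate}
\item[(i)] every $d_i$ is divisible by $8$;
\item[(ii)] every $d_i$ is divisible by $12$;
\item[(iii)] every $d_i$ is divisible by $4$, and $k\le10$.
\end{enumerate}
Then for infinitely many $n$ we have $v_{n+i}-v_{n+i-1}=d_i$ for $1\le i\le k$.
\end{thm}

Put $H_m=\liminf_n(v_{n+m}-v_n)$. Theorem \ref{two} gives $H_1=2$ and $H_2=4$.
For large $m$ we find $H_m$ to within a factor $6/5+o(1)$.

\begin{thm}\label{dense}
We have $H_m\le\frac{24}5(m-1)$ for $m\ge2$, and $H_m\ge(4-o(1))m$ as
$m\to\infty$. The upper Banach density of $\cV$ lies between $5/24$ and $1/4$.
\end{thm}

The bounds involving 4 and $1/4$ are immediate from work of Ford, Konyagin and
Pomerance \cite{FKP}. Everything else comes from one general theorem.

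\begin{thm}\label{main}
Let $B$ be a positive integer and let $\cH\subseteq[-B,B]$ be a set of integers.
Suppose that every element of $\cH$ is $0,4,8,12$ or $16$ modulo $24$, apart
from at most one element, which is $6,10,18,20$ or $22$ modulo $24$. Then, for a
sequence of $x$ tending to infinity, there are $x^{1-o(1)}$ multiples $n$ of
$24$ in $(x,2x]$ with
\[
\{h:\ |h|\le B,\ n+h\in\cV\}=\cH.
\]
\end{thm}

We do not prove that the upper Banach density equals $1/4$. What is missing is
the class $20\bmod24$, in which totients are as sparse as primes; see the
Remarks at the end of Section \ref{sec:main}.

We represent the numbers $n+h$ as $(p-1)(q-1)$ or $2(p-1)(q-1)$, forcing them to
have many divisors $p-1$ in the manner of Prachar \cite{Pr}. To make $q$ prime
one has to pass the parity barrier. For this we build on OpenAI's Type II
estimate for shifted primes \cite[Theorem 3.1]{OA}, which has been extended in
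\cite[Theorem 28]{Ch}. The plan of Section \ref{sec:det} is due to \cite{OA}:
pass to a determinant equation, pad it with a common factor, subtract the major
arcs, and model divisibility by random lines by means of a high trace.

Those estimates save a power of $\log x$, while our weights need a larger saving
with arbitrary coefficients. We obtain it by padding with very small primes and
keeping only one large prime at each end of the equation. The problem then
becomes one about the norm of a random submatrix, of the kind studied in
\cite{RV}, and Tropp's matrix Chernoff inequality \cite{Tr} replaces the
combinatorial expansion in \cite{OA}. No result of \cite{OA} or \cite{Ch} is
assumed. On the major arcs we follow Matom\"aki and Radziwi\l\l{} \cite{MR}. In
Section \ref{sec:main} the different shifts $h$ are separated by a
Cauchy--Schwarz argument like that of Green and Tao \cite{GT}.

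\section{Proof of Theorems \ref{two}--\ref{dense}}

Here we assume Theorem \ref{main}. To realize the gaps $d_1,\ldots,d_k$, it is
enough that some translate of $\{0,d_1,d_1+d_2,\ldots,d_1+\cdots+d_k\}$ satisfy
its hypothesis.

\begin{proof}[Proof of Theorem \ref{long}]
In cases (i) and (ii) no translation is needed. In case (iii), translate by
$0,4,\ldots,20$. Each element lands in $20\bmod24$ exactly once, and there are
at most 11 elements. So one of the six translates has at most one element in
that class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
If $4\mid d_1$ and $4\mid d_2$, use Theorem \ref{long}. Otherwise two of
$0,d_1,d_1+d_2$ are congruent modulo 4, and the third is not congruent to them.
Four translations modulo 24 move the third to $6,10,18$ or $22$, and the other
two to multiples of 4. At most two of these four produce an element of
$20\bmod24$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
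We know that $H_2=4$. For $m\ge3$, let $\cH$ consist of 6 and the first $m$
nonnegative integers that are $0,4,8,12$ or $16$ modulo 24. Its diameter is
$4(m-1)+4\lfloor(m-1)/5\rfloor$. This gives the upper bound for $H_m$ and the
lower bound for the density. By \cite[Theorem 2]{FKP}, for each $\eps>0$ there
is an $M$ such that all but $\eps M$ of the classes $a\bmod4M$ with
$a\equiv2\pmod4$ are free of totients. This gives the other two bounds.
\end{proof}

\section{Notation and classical estimates}

From now on $x$ is large, the letters $r,\ell$ denote primes, $m\sim M$ means
$M<m\le2M$, $\tau$ is the divisor function, and
$\e(\theta)=\exp(2\pi i\theta)$. Norms of matrices are operator norms. Put
\[
L=\log x,\quad y=L^{1/20},\quad \Pi=\prod_{r\le y}r,\quad Q=\Pi^4,\quad
P=\exp(L^{1/10}),\quad z=2P.
\]
Thus $L=\Pi^{o(1)}$, $Q=P^{o(1)}$ and $P=x^{o(1)}$. Let $\vartheta(n)=\log n$
for prime $n$, and $\vartheta(n)=0$ otherwise. With $V=\prod_{r\le z}(1-1/r)$,
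let $\Lambda_z(n)=1/V$ if $n$ has no prime factor up to $z$, and
$\Lambda_z(n)=0$ otherwise. Set
\[
f=\vartheta-\Lambda_z .
\]

\begin{lem}\label{good}
There are arbitrarily large $x$ for which both of the following hold.

\emph{(a)} For fixed $C$ and $\exp(L^{1/2})\le X\le x^2$,
\[
\sum_{q\le X^{1/3}}\tau(q)^C\max_{(b,q)=1}\ \max_{2\le t\le X}
\Big|\pi(t;q,b)-\frac{\operatorname{li}t}{\phi(q)}\Big|\ll X\exp(-L^{1/6}).
\]

\emph{(b)} For $x^{1/20}\le M\le x^2$, $|t|\le x^2$, $q\le\exp(L^{1/5})$ and all $b$,
\[
\sum_{m\le M,\ m\equiv b\,(q)}\mu(m)m^{it}\ll M\exp(-L^{1/4}).
\]
\end{lem}

\begin{proof}
We avoid exceptional zeros as in \cite{Mai}. Let $Y=\exp(L^{1/5})$. By the
Landau--Page theorem, the primitive $L$-functions of conductor at most $Y$ have
between them at most one real zero above $1-c/\log Y$. If there is one above
$1-c/(2\log Y)$, increase $x$ until it equals $1-c/(2\log Y)$. So we may suppose
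that there is none above $1-c/(2\log Y)$.

Part (a) now follows from the proof of the Bombieri--Vinogradov theorem in
\cite[Chapter 28]{Dav}. Conductors above $Y$ contribute $O(XL^{O(1)}/Y)$, and
each primitive character of smaller conductor contributes
$O(X\exp(-c'L^{1/4}))$ by \cite[Chapter 20]{Dav}. The factor $\tau(q)^C$ is
inserted by Cauchy's inequality and the trivial bound.

For (b), the Vinogradov--Korobov region \cite[Chapter 9]{Mon} gives
$1/L(s,\chi)\ll(\log x)^{O(1)}$ for moduli up to $Y$, $\Re s\ge1-L^{-7/10}$ and
$|\Im s|\le x^3$. Remove the factor $(b,q)$ from $m$, expand in characters and
apply Perron's formula.
\end{proof}

\emph{Henceforth $x$ is as in Lemma \ref{good}.}

We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in the following
form. Given a set of primes up to $Z$ and a level $Z^s$ with $s$ large, there
are weights $\lambda^\pm_d$, bounded by 1 and supported on the squarefree
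products $d\le Z^s$ of these primes, with two properties. The indicator that $n$
is free of these primes lies between $\sum_{d\mid n}\lambda_d^-$ and
$\sum_{d\mid n}\lambda_d^+$. Also
\[
\sum_d\lambda_d^\pm g(d)=(1+O(e^{-s}))\prod_r(1-g(r))
\]
for multiplicative $g$ with $0\le g(r)\le1/2$ and $g(r)\ll1/r$, the product
being over the given primes.

\begin{lem}\label{upper}
Fix $t$. Let $F_1,\ldots,F_t$ be pairwise nonproportional polynomials of degree
one with integer coefficients of size $x^{O(1)}$. Let $X\ge2$ and
$2\le z_j\le X^{O(1)}$. In an interval of length $X$, the number of $u$ for
which each $F_j(u)$ is free of primes up to $z_j$ is
$O(X(\log L)^t/\prod_j\log z_j)$.
\end{lem}

\begin{proof}
Let $\Delta\le x^{O(1)}$ be the absolute value of the product of the leading
coefficients and the pairwise resultants. Apply an upper bound sieve with the
primes not dividing $\Delta$, and use $\Delta/\phi(\Delta)\ll\log L$.
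\end{proof}

We also need the standard divisor bound
\begin{equation}\label{div}
\sum_{u\le X}\tau(au+b)^C\ll XL^{O(1)}\qquad(x^{1/3}\le X\le x^2,\ |b|<a\le x),
\end{equation}
for fixed $C$ and fixed $b\ne0$.

Finally, let $\mathsf X_j$ be independent random positive semidefinite matrices
of order $d$, with $\|\mathsf X_j\|\le b$ and $\|\sum\EE\mathsf X_j\|\le m$. The
matrix Chernoff inequality \cite[Theorem 1.1]{Tr} bounds
$\PP(\|\sum\mathsf X_j\|\ge t)$ by $d(em/t)^{t/b}$ for $t\ge m$. Hence
\begin{equation}\label{chernoff}
\PP\Big(\Big\|\sum\mathsf X_j\Big\|>8m+bL\Big)\le d/x .
\end{equation}

\section{A determinant equation}\label{sec:det}

\begin{prop}\label{det}
Let $1\le A\le\Pi$, $x^{1/20}\le M\le N$ and $MN\le x^{1.01}$. Let $\cP,\cP'$ be
disjoint sets of primes in $(P,2P]$, and let
$\alpha,\alpha',\gamma,\gamma',\delta,\delta'$ be complex coefficients bounded
by $1$. Suppose that one of $\gamma,\delta$ is the restriction of $\mu\chi$ to
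an interval, where $\chi$ is a character of modulus at most $\Pi$, and that the
other is supported on integers exceeding $x^{2/5}$. Then
\begin{equation}\label{detsum}
\sum_{a\ell(mn-1)=a'\ell'(m'n'-1)}
\alpha(a,\ell)\alpha'(a',\ell')\gamma_m\delta_n\gamma'_{m'}\delta'_{n'}
\ll A^{3/5}LPMN,
\end{equation}
where $a,a'\sim A$ are coprime divisors of $\Pi$, $\ell\in\cP$, $\ell'\in\cP'$,
$m,m'\sim M$ and $n,n'\sim N$.
\end{prop}

The proof occupies this section.

\subsection{Padding}
For divisors $\rho,\rho'$ of $\Pi$ put $a=\rho/(\rho,\rho')$ and
$a'=\rho'/(\rho,\rho')$. Each coprime pair $a,a'$ arises from
$\tau(\Pi)/\tau(aa')$ pairs $\rho,\rho'$. Let
$\tau_0=\max_{b\le4A^2}\tau(b)\ll A^{1/10}$. Put
$\omega=\tau(aa')\alpha(a,\ell)\alpha'(a',\ell')/\tau_0$ if $a,a'\sim A$, and
$\omega=0$ otherwise. For a function $\kappa$ on $\ZZ$ define
\[
\cS(\kappa)=\sum\omega\,\gamma_m\delta_n\gamma'_{m'}\delta'_{n'}\,
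\kappa\big(\rho\ell(mn-1)-\rho'\ell'(m'n'-1)\big),
\]
summed over all $\rho,\rho'\mid\Pi$ and all $\ell,\ell',m,m',n,n'$ as above. If
$\kappa_0$ is the indicator of $\{0\}$, the sum in \eqref{detsum} equals
$\tau_0\cS(\kappa_0)/\tau(\Pi)$. So we must prove
\begin{equation}\label{goal}
\cS(\kappa_0)\ll\tau(\Pi)A^{1/2}LPMN .
\end{equation}

Let $\cF$ be the set of fractions modulo 1 with denominator at most $Q$. Put
$H=\lfloor P/Q^2\rfloor$, $\Phi(\theta)=|H^{-1}\sum_{h\le H}\e(h\theta)|^2$, and
\[
\kappa^\sharp(t)=\sum_{\zeta\in\cF}\int_0^1\Phi(\theta-\zeta)\e(t\theta)\,d\theta,
\qquad\kappa^\flat=\kappa_0-\kappa^\sharp .
\]
Then $\kappa^\sharp$ is supported on $|t|<H$, and
$|\kappa^\sharp|\le Q^2/H=P^{-1+o(1)}$. For $|\theta|\le1/2$ we have
$\Phi(\theta)\ll(H\theta)^{-2}$ and $1-\Phi(\theta)\ll(H\theta)^2$. The points
of $\cF$ are $Q^{-2}$-separated. So the Fourier transform
$\widehat\kappa^\flat(\theta)=1-\sum_\zeta\Phi(\theta-\zeta)$ satisfies
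\begin{equation}\label{khat}
\widehat\kappa^\flat\ll1\ \text{ everywhere},\qquad
\widehat\kappa^\flat\ll Q^{-2}\ \text{ within distance $Q/P$ of }\cF .
\end{equation}

\subsection{The major arcs}
Put $X_0=PMN$. We show that $\cS(\kappa^\sharp)\ll X_0$. For fixed $\rho,\rho'$ let
\[
S(\theta)=\sum_{\ell,m,n}\alpha(a,\ell)\gamma_m\delta_n\e(\theta\ell(mn-1)),
\]
and define $S'$ likewise. The pair $\rho,\rho'$ contributes at most
\[
\sum_{\zeta\in\cF}\int_{-1/2}^{1/2}\Phi(\theta)
|S(\rho\zeta+\rho\theta)S'(-\rho'\zeta-\rho'\theta)|\,d\theta .
\]
An integer of size $x^{O(1)}$ has $O(L)$ prime factors, so Parseval's identity
gives $\int_0^1(|S|^2+|S'|^2)\ll X_0L^4$. The range $|\theta|>Q^5/P$, where
$\Phi\ll Q^{-6}$, is therefore acceptable. By Cauchy's inequality it remains to
prove that, for $\zeta\in\cF$ and every fixed $C\ge8$,
\begin{equation}\label{arc}
\int_{|\theta|\le Q^6/P}|S(\zeta+\theta)|^2d\theta\ll X_0Q^{-C}.
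\end{equation}

Split $\ell,m,n$ into classes modulo the denominator of $\zeta$, and remove
$\e(-\theta\ell)$ by partial summation. This costs a factor $Q^{O(1)}$. It
replaces $S(\zeta+\theta)$ by $\sum_jc_j\e(\theta j)$, where
$c=\beta*\gamma*\delta$, the sequence $\beta$ is bounded by 1 and supported on
$\cP$, and $\gamma,\delta$ are now restricted to residue classes. Write
$c(t)=\sum c_jj^{it}$, and similarly $\beta(t),\gamma(t),\delta(t)$. Let
$T=MNQ^7$, and fix a smooth $\Psi$ supported in $[1/2,9]$ and equal to 1 on
$[1,8]$. Mellin inversion gives
\[
\sum_jc_j\e(\theta j)=\frac1{2\pi}\int_{-\infty}^\infty c(t)
\int_0^\infty\Psi(u/X_0)\e(\theta u)u^{-it}\frac{du}u\,dt .
\]
For $|\theta|\le Q^6/P$ and $|t|>T$, the inner integral is $O(|t|^{-10})$ by
integration by parts. To the part with $|t|\le T$ we apply Plancherel's theorem
twice, first in $\theta$ and then in $\log u$. Hence
\[
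\int_{|\theta|\le Q^6/P}\Big|\sum_jc_j\e(\theta j)\Big|^2d\theta
\ll1+\frac1{X_0}\int_{-T}^T|\beta(t)\gamma(t)\delta(t)|^2dt .
\]

By the mean value theorem for Dirichlet polynomials, the $t$ with
$|\beta(t)|\le PQ^{-C}$ contribute $\ll P^2Q^{-2C}TMNL^3\ll X_0^2Q^{-C}$ to the
last integral. The rest of it is bounded, up to a constant, by a sum over a
1-separated set $\cT$ on which $|\beta(t)|>PQ^{-C}$. With
$j=\lceil\log T/\log P\rceil$, the discrete mean value theorem
\cite[Theorem 9.4]{IK} applied to $\beta(t)^j$ gives
\[
|\cT|(PQ^{-C})^{2j}\ll L(2P)^jj!\,P^j .
\]
Thus $|\cT|\ll L(2jQ^{2C})^j=x^{o(1)}$.

Suppose that $\gamma$ is the M\"obius factor; the other case is symmetric. Lemma
\ref{good}(b) gives $\gamma(t)\ll MQ^{-C}$. Van der Corput's estimate gives
\[
\sum_{n\sim N}n^{it}\ll\frac N{1+|t|}+N^{1/2}T^{1/6}L\qquad(|t|\le2T).
\]
Since $N\gg x^{2/5}$, the Hal\'asz--Montgomery inequality yields
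\[
\sum_{t\in\cT}|\delta(t)|^2\ll NL\big(N+|\cT|N^{1/2}T^{1/6}\big)\ll N^2L .
\]
So $\cT$ also contributes $O(X_0^2Q^{-C})$, and \eqref{arc} follows.

\subsection{Cells}
We regard $\cS(\kappa^\flat)$ as a bilinear form. Its \emph{rows} are the
triples $(\rho,\ell,\bu)$ with $\bu=(\rho\ell m,n')$, carrying the coefficient
$\gamma_m\delta'_{n'}$. Its \emph{columns} are the triples $(\rho',\ell',\bu')$
with $\bu'=(\rho'\ell'm',n)$, carrying the coefficient $\gamma'_{m'}\delta_n$.
The matrix entries are
\begin{equation}\label{entry}
\omega\,\kappa^\flat\big(\det(\bu,\bu')-\rho\ell+\rho'\ell'\big).
\end{equation}
There are $O(\tau(\Pi)PMN)$ rows and columns, and a given vector occurs in at
most $P^{o(1)}$ of them.

Put $\sigma_j=(1+1/(MN))^j$ for $j\in\ZZ$. \emph{Cell} $j$ consists of the rows
with $\sigma_j\le u_1/u_2<\sigma_{j+1}$ and the columns with
$|u'_1/u'_2-\sigma_j|\le7\sigma_j/(MN)$. Each column lies in $O(1)$ cells, and
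we ignore cells without rows. If \eqref{entry} is nonzero, then $\rho'<2\rho$
and
\[
|\det(\bu,\bu')|\le5\rho P\le5u_1u_2'/(MN).
\]
So the column lies in the cell of the row, and $\cS(\kappa^\flat)$ is the sum of
the contributions of the cells.

The vectors of cell $j$ lie in the parallelogram
\[
\cB=\{\bv:\ |v_2|\le2N,\ |v_1-\sigma_jv_2|\le14\sigma_j/M\}.
\]
Its area $|\cB|=112\sigma_jN/M$ satisfies $P\le|\cB|\le500\rho P$ for every
label $\rho$ of a row or column of the cell. Also $|\det(\bv,\bv')|\le|\cB|$ for
$\bv,\bv'\in\cB$. Let $\mu_1\le\mu_2$ be the successive minima of $\cB$ with
respect to $\ZZ^2$. Minkowski's second theorem gives $\mu_1\mu_2|\cB|\le4$. As
the dimension is two, there are integer vectors $\bb\in\mu_1\cB$ and
$\bb'\in\mu_2\cB$ with $\det(\bb,\bb')=1$. Call the cell \emph{flat} if
$\mu_1<P^{-9/10}$, and \emph{round} otherwise.

\subsection{Flat cells}
In a flat cell $|b_2|\le2NP^{-9/10}$, and
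\[
|\det(\bb,\bv)|\le Y:=500\Pi P^{1/10}\qquad(\bv\in\cB).
\]
A row vector $\bu$ has $u_1,u_2>2Y$. So we may take $b_1,b_2>0$, and then
$b_1\le2b_2u_1/u_2\ll\Pi PMb_2/N$. Given $\bb$ and $\det(\bb,\bu)$, the vector
$\bu$ is determined up to multiples of $\bb$, which leaves $O(N/b_2)$ choices.
Summing over $\bb$ and the determinant, we find that the flat cells have at most
$MNP^{1/5+o(1)}$ rows in all.

Fix such a row and put $d=\gcd(u_1,u_2)$. The number of $\bu'$ with $u'_2\sim N$
and $|\det(\bu,\bu')|\le5\Pi P$ is $O(\Pi P+d)$. The sum of $d$ over all rows is
at most $MNP^{1+o(1)}$. Since $|\kappa^\sharp|\le P^{-1+o(1)}$, the part
$\kappa^\sharp$ of \eqref{entry} contributes at most $MNP^{1/5+o(1)}$ in the
flat cells.

For the part $\kappa_0$, fix also $\rho'$, and suppose that
$\det(\bu,\bu')=\rho\ell-\rho'\ell'$. Then
\begin{equation}\label{cong}
u'_1\equiv0,\qquad mu'_2\equiv1\pmod{\ell'}.
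\end{equation}
Put $h=\det(\bb,\bu')$, so that $|h|\le Y$ and $\ell'\mid hm-b_1$. If
$m\nmid b_1$, each $h$ allows $O(L)$ primes $\ell'$. If $m\mid b_1$, then $m$
divides $\det(\bb,\bu)$, which must therefore vanish. In that case $\bu=d\bb$
and $\rho\ell-\rho'\ell'=dh$, so $h$ determines $\ell'$.

Given $\ell'$, the determinant and \eqref{cong} fix $\bu'$ up to multiples of
$\ell'\bu/d$. Here $d\le2\Pi P$, because $d$ divides $\rho\ell-\rho'\ell'\ne0$.
This leaves $O(\Pi)$ choices of $\bu'$. So each row meets at most
$P^{1/10+o(1)}$ columns. Altogether the flat cells contribute $O(PMN)$.

\subsection{A model for round cells}
In a round cell put $Y_1=\lceil\mu_2|\cB|\rceil$ and
$Y_2=\lceil\mu_1|\cB|\rceil$. Then $\mu_2\le1$ and
\[
P^{1/10}\le Y_2\le Y_1\le5P^{9/10},\qquad Y_1Y_2\le5|\cB|\ll\Pi P .
\]
Every vector of the cell is $s_1\bb+s_2\bb'$, with $\bs=(s_1,s_2)\neq0$ in the
\emph{box} $|s_1|\le Y_1$, $|s_2|\le Y_2$. Its first coordinate is
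$\xi\cdot\bs$, where $\xi=(b_1,b'_1)$ is primitive. Call $(Y_1,Y_2,\xi\bmod\Pi)$
the \emph{type} of the cell. There are at most $P^2$ types.

We enlarge the matrix of the cell by dropping the conditions $\ell\mid u_1$ and
$\ell'\mid u'_1$. Let $\sT$ have as rows all $(\rho,\ell,\bs)$ with $\bs\ne0$ in
the box and
\[
\rho\mid\Pi,\qquad Y_1Y_2\le2500\rho P,\qquad\rho\mid\xi\cdot\bs,\qquad\ell\in\cP .
\]
Define the columns in the same way with $\cP'$, and let the entries be
$\omega\,\kappa^\flat(\det(\bs,\bs')-\rho\ell+\rho'\ell')$. This matrix depends
only on the type. It has at most $P^{2+o(1)}$ rows and columns.

For $\eta\in\ZZ^2$, let $\sD_\ell(\eta)$ be the diagonal projection onto the
rows with label $\ell$ and $\ell\mid\eta\cdot\bs$. If $\eta\equiv0\pmod\ell$,
put $\sD_\ell(\eta)=0$ instead. Let $\sD=\sum_\ell\sD_\ell$, and define
$\sD'_{\ell'}$ and $\sD'$ likewise for the columns. The matrix of the cell is a
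submatrix of $\sD(\xi)\sT\sD'(\xi)$.

\begin{lem}\label{norms}
For all $\ell,\ell'$ and all possible values of $\sD_\ell$ and $\sD'_{\ell'}$,
\[
\|\sT\|\ll P,\qquad
\|\sD_\ell\sT\|^2+\|\sT\sD'_{\ell'}\|^2\ll AP,\qquad
\|\sD_\ell\sT\sD'_{\ell'}\|\ll1 .
\]
\end{lem}

\begin{proof}
Consider the block of $\sT$ with given $\rho,\rho'$. There $\omega$ is a bounded
function of $\ell$ times a bounded function of $\ell'$. Write $\kappa^\flat$ as
a Fourier integral, and apply Cauchy's inequality and Parseval's identity to the
sums over $\ell$ and $\ell'$. This bounds the norm of the block by
\[
\sup_\theta|\widehat\kappa^\flat(\theta)|\cdot
\big\|\big(\e(\theta\det(\bs,\bs'))\big)_{\bs,\bs'}\big\|,
\]
where $\bs,\bs'$ run over the whole box. The last matrix is the tensor product
of $(\e(\theta s_1s'_2))$ and its adjoint, so its norm is $O(Y_1Y_2)$. If
$\theta$ is within $q^{-2}$ of a reduced fraction with denominator $q$,
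Vinogradov's bilinear estimate \cite[Chapter 13]{IK} bounds this norm by
$O((Y_1Y_2/q+Y_1+q)\log2q)$. When $\theta$ is not within $Q/P$ of $\cF$,
Dirichlet's theorem provides such a $q$ with $Q<q\le P/Q$. By \eqref{khat}, the
block has norm $O(L\Pi P/Q)$. There are at most $\Pi^2$ blocks, which proves the
first bound.

For the other bounds we treat $\kappa^\sharp$ and $\kappa_0$ separately. The
sides of the box are shorter than $P$, so a line modulo $\ell$ contains $O(Y_1)$
of its points. Thus $\sD_\ell$ and $\sD'_{\ell'}$ have rank at most
$P^{9/10+o(1)}$. The $\kappa^\sharp$ parts of $\sD_\ell\sT$ and $\sT\sD'_{\ell'}$
therefore have squared Hilbert--Schmidt norm at most $P^{9/10+o(1)}$. For
$\sD_\ell\sT\sD'_{\ell'}$ the bound is $P^{-1/5+o(1)}$.

The entries of the $\kappa_0$ part are bounded by 1, and vanish unless
\begin{equation}\label{edge}
\det(\bs,\bs')=\rho\ell-\rho'\ell',\qquad a,a'\sim A .
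\end{equation}
Fix a row. We claim that \eqref{edge} holds for at most one column selected by
$\sD'_{\ell'}$, and for $O(AP)$ columns in all. The same is then true with rows
and columns interchanged, and Schur's test gives the lemma.

The selected $\bs'$ lie on a line through the origin modulo $\ell'$. On this
line the linear form $\det(\bs,\cdot)$ takes the nonzero value $\rho\ell$ at
most once. This determines $\bs'$ modulo $\ell'$, hence $\bs'$ itself, and then
\eqref{edge} determines $\rho'$. This is the first claim.

For the second, note that $a$ and $a'$ determine $\rho'$, so there are $O(A^2)$
choices of $\rho'$. Fix one. Use the basis of any cell of the given type to turn
$\bs,\bs'$ into vectors $(\rho w,u_2)$ and $(\rho'w',u'_2)$. Then \eqref{edge}
reads $awu'_2-a'w'u_2=a\ell-a'\ell'$. So $wu'_2\equiv\ell\pmod{a'}$, which
determines $u_2'$ modulo $a'$. Hence $\bs'$ lies in at most $\Pi^2/(\rho'a')$
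classes modulo $\Pi$. As $Y_2\ge\Pi$, the number of such $\bs'$ is
$\ll Y_1Y_2/(\rho'a')\ll P/A$. Each of them determines $\ell'$.
\end{proof}

\subsection{Random restriction}
Fix a type, and first let $\eta$ be uniformly distributed modulo
$\prod_{\ell\sim P}\ell$. The projections $\sD_\ell,\sD'_{\ell'}$ are then
independent, and each row or column is selected with probability at most $1/P$.
Let $\sB$ be a fixed matrix of the same shape as $\sT$. Apply \eqref{chernoff}
to $\sB\sD'\sB^*=\sum_{\ell'}\sB\sD'_{\ell'}\sB^*$. With probability at least
$1-P^3/x$,
\begin{equation}\label{restrict}
\|\sB\sD'\|^2\le8\|\sB\|^2/P+L\max\|\sB\sD'_{\ell'}\|^2,
\end{equation}
where the maximum is over all $\ell'$ and all possible values of $\sD'_{\ell'}$.

Use this with $\sB=\sT$, and with each of the $O(P^2)$ possible matrices
$\sD_\ell\sT$. By Lemma \ref{norms}, outside an event of probability
$P^{O(1)}/x$,
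\[
\|\sT\sD'\|^2\ll LAP,\qquad\max\|\sD_\ell\sT\sD'\|^2\ll A+L .
\]
Fix such a $\sD'$, and apply the analogue of \eqref{restrict} for rows to
$\sT\sD'$. We find that $\|\sD\sT\sD'\|\le\Theta:=C_0LA^{1/2}$, with $C_0$
absolute, outside an event of probability $P^{O(1)}/x$. The norm is always at
most $P^3$. So, with $R=\lfloor L^{1/2}\rfloor$ and $P^{O(R)}=x^{o(1)}$,
\begin{equation}\label{trace}
\EE\operatorname{tr}\big((\sD\sT\sD'\sT^*\sD)^R\big)\ll P^3\Theta^{2R}.
\end{equation}

The trace is a sum of $P^{O(R)}$ terms of size at most $4^R$. Each term is
periodic in both coordinates of $\eta$, with period at most $(2P)^{2R}$. Since
$M\ge x^{1/20}$, the bound \eqref{trace} remains true when $\eta$ is uniform on
the integer points of $[-P^2M,P^2M]^2$. Call such a point \emph{bad} if
$\|\sD(\eta)\sT\sD'(\eta)\|>2\Theta$ for some type. By Markov's inequality there
are at most $P^{O(1)}4^{-R}M^2$ bad points.

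The vector $\xi$ of a round cell lies in this square, because
$\bb,\bb'\in\cB$. One of its coordinates is at least $M/2$ in size, because
$\xi\cdot\bs>PM$ for a row of the cell. The equation $\det(\bb,\bb')=1$ fixes
$(b_2,b_2')\in[-2N,2N]^2$ up to multiples of $\xi$. As $M\le N$, each $\xi$
comes from $O(N/M)$ bases. The basis and the coordinates $\bs$ of one row
determine the cell. Hence at most $P^{O(1)}4^{-R}MN$ round cells have a bad
$\xi$. Each contributes at most $P^{O(1)}$, for a total of $O(MN)$.

Every other round cell has a matrix of norm at most $2\Theta$. It contributes at
most $\Theta$ times its total number of rows and columns. These contributions
sum to $O(\Theta\tau(\Pi)PMN)$. This proves \eqref{goal}, and with it
Proposition \ref{det}.\qed

\section{Primes of the form $a\ell u+1$}

\begin{prop}\label{ms}
Let $1\le A\le\Pi$, $x^{0.99}\le X\le x$ and $|\alpha(a,\ell)|\le1$. Then
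\[
\sum_{u\le X}\Big|\sum_{\substack{a\sim A\\a\mid\Pi}}\ \sum_{\ell\sim P}
\alpha(a,\ell)f(a\ell u+1)\Big|^2\ll XA^{7/4}P^2L^{O(1)} .
\]
\end{prop}

\begin{proof}
Let $U=x^{1/20}$ and $U'=x^{2/5}$. Let $\lambda^+$ be the upper sieve weights of
level $U'$ for the primes up to $z$. Vaughan's identity gives $f=F_0+F_1+F_2$,
where
\begin{gather*}
F_0=(\vartheta-\Lambda)+\Lambda_{\le U'}+(V^{-1}\lambda^+*1-\Lambda_z),\qquad
F_2=\mu_{>U}*(\Lambda_{>U'}*1),\\
F_1(q)=\sum_{m\mid q}\lambda_m(q),\\
\lambda_m(q)=\mu_{\le U}(m)\log(q/m)-(\mu_{\le U}*\Lambda_{\le U'})(m)
-V^{-1}\lambda^+_m .
\end{gather*}
We prove the bound for each $F_j$ in place of $f$. Write $b=a\ell$.

By the fundamental lemma, $\sum_{u\le X}|F_0(bu+1)|\ll X\exp(-\sqrt L)$. Also
$F_0\ll L\tau$. Cauchy's inequality and \eqref{div} give
$\sum_{u\le X}|F_0(bu+1)|^2\ll X/P$, which suffices.

For $F_1$ we use Ramanujan sums $c_d$. Since
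$\one_{m\mid q}=m^{-1}\sum_{d\mid m}c_d(q)$, for $q=bu+1$ we have
\[
F_1(q)=\sum_{\substack{d\le UU'\\(d,b)=1}}w_{b,d}(q)c_d(q),\qquad
w_{b,d}(q)=\sum_{\substack{d\mid m\\(m,b)=1}}\frac{\lambda_m(q)}m .
\]
For $j\le P^{O(1)}$ and $x^{1/25}\le t\le x$, the prime number theorem gives
\[
\sum_{\substack{m\le t\\(m,j)=1}}\frac{\mu(m)}m\ll e^{-c\sqrt L},\qquad
-\sum_{\substack{m\le t\\(m,j)=1}}\frac{\mu(m)\log m}m
=\frac j{\phi(j)}+O(e^{-c\sqrt L}).
\]
Let $d\le z$, and ignore errors $O(e^{-c'\sqrt L})$. The first term of
$\lambda_m$ then contributes $\mu(d)b/\phi(bd)$ to $w_{b,d}$, and the second
contributes 0. The third contributes 0 unless $d$ is squarefree. In that case
the identity $\one_{d\mid m}=\sum_{j\mid d}\mu(j)\one_{(m,j)=1}$ and the
fundamental lemma show that it contributes
\[
-\sum_{j\mid d}\mu(j)\frac{bj}{\phi(bj)}=-\frac{\mu(d)b}{\phi(bd)}.
\]
So the terms $d\le z$ contribute $O(1/P)$ to $F_1(q)$.

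Let $F_b(u)$ be the sum of the terms with $d>z$. As a function of $u\le X$, the
coefficient $w_{b,d}$ has size and total variation $O(L^2/d)$. When
$(d,b)=(d',b')=1$, the function $c_d(bu+1)c_{d'}(b'u+1)$ has mean
$\one_{d=d'}c_d(b-b')$. Its partial sums differ from their expected values by
$O(dd'L^2)$, as one sees from $c_d(q)=\sum_{j\mid(d,q)}j\mu(d/j)$. For $b\ne b'$,
partial summation gives
\begin{align*}
\sum_{u\le X}F_b(u)F_{b'}(u)
&\ll XL^4\sum_{d>z}\frac{(d,b-b')}{d^2}+x^{9/10}L^{O(1)}\\
&\ll\frac{XL^4\tau(|b-b'|)}z\ll XP^{-1/2}.
\end{align*}
For $b=b'$ the sum is $O(XL^{O(1)})$ by \eqref{div}. This settles $F_1$.

Finally, split $F_2$ into $O(L^2)$ dyadic pieces $2L\,\gamma*\delta$, with
$\gamma,\delta$ bounded by 1 and supported on $m\sim M$ and $n\sim N$. We name
the factors so that $M\le N$. Only pieces with $MN\le5APX$ matter. For each of
them, extend the sum to all $u\ge1$ and expand the square. We obtain a sum over
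the solutions of
\begin{equation}\label{pair}
mn-1=a_1\ell_1u,\qquad m'n'-1=a_2\ell_2u .
\end{equation}
Put $g=(a_1,a_2)$. There are $O(A^{7/4}P^2)$ quadruples
$(a_1,\ell_1,a_2,\ell_2)$ with $\ell_1=\ell_2$ or $g>A^{1/4}$. By \eqref{div},
each contributes $O(XL^{O(1)})$. For the others, since $a_1\ell_1$ is
squarefree, \eqref{pair} is soluble in $u$ exactly when
\[
(a_2/g)\ell_2(mn-1)=(a_1/g)\ell_1(m'n'-1)\quad\text{and}\quad mn\equiv1\pmod g .
\]
Detect the congruence by averaging $\chi(m)\chi(n)$ over the characters modulo
$g$. Write $\one_{\ell_1\ne\ell_2}$ as four times the average of
$\one_{\ell_2\in\cP}\one_{\ell_1\in\cP'}$ over all partitions of the primes in
$(P,2P]$ into two sets $\cP,\cP'$. Proposition \ref{det} bounds these terms by
\[
\ll\sum_{g\le A^{1/4}}(A/g)^{3/5}LPMN\ll XA^{17/10}P^2L .\qedhere
\]
\end{proof}

\section{Totients in a prescribed pattern: proof of Theorem \ref{main}}
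\label{sec:main}

By adding elements outside $[-B,B]$ and enlarging $B$, we may assume that
$\cH=\{h_0,h_1,\ldots,h_k\}$ with $k\ge1$, where $h_0$ is the exceptional
element. Implied constants now depend on $B$. Put $c_i=2$ if
$h_i\equiv2\pmod3$, and $c_i=1$ otherwise. Then $3\nmid h_i+c_i$ for all $i$,
$4c_i\mid h_i$ for $i\ge1$, $2c_0\mid h_0$, and $4\nmid h_0+c_0$. We look for
odd primes $q_0$ and $p_i<q_i$ with
\begin{equation}\label{rep}
n+h_0=c_0(q_0-1),\qquad n+h_i=c_i(p_i-1)(q_i-1)\quad(1\le i\le k).
\end{equation}
These numbers are $\phi(c_0^2q_0)$ and $\phi(c_i^2p_iq_i)$.

\subsection{The construction}
Let $w=2B+2k+4$ and $E_0=2^w\prod_{r\le w}r$. Choose $n_0$ with $2^w\,\|\,n_0$
and $3\mid n_0$, and choose $g_i^0$ coprime to $E_0$, so that no odd prime
$r\le w$ divides
\begin{equation}\label{local}
(n_0+h_0+c_0)\prod_{i=1}^k(2g_i^0+1)(n_0+h_i+2c_ig_i^0).
\end{equation}
Modulo 3 we take $2g_i^0\equiv1$. Modulo $r\ge5$, the number $n_0$ has to avoid
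one class, and then each $g_i^0$ has to avoid at most three.

Put
\[
J=\lfloor\exp\sqrt{\log L}\rfloor,\qquad K=J^2,\qquad G=\exp(L^{1/2}).
\]
Thus $K=L^{o(1)}$, while $J$ exceeds every fixed power of $\log L$. Among the
primes that are $1\bmod E_0$, fix $2kK$ disjoint subsets of $(y/2,y]$, each of
size $\gg y/(K\log y)$, and $kJ$ disjoint subsets of $(P,2P]$, each of size
$\gg P/(J\log P)$. Draw one prime uniformly from each set, and name the results
\[
r_{i,t,0},\ r_{i,t,1}\quad(1\le t\le K),\qquad\ell_{i,s}\quad(1\le s\le J),
\]
for $1\le i\le k$. These are the \emph{marks} of index $i$. Also draw $g_i$
uniformly from the squarefree integers $g\sim G^i$ that are $g_i^0\bmod E_0$ and
have no prime factor up to $z$. There are $\asymp G^i/\log z$ of these. All
draws are independent.

Let $E_i$ be the product of $g_i$ and the marks of index $i$, and let
$E=E_0E_1\cdots E_k=x^{o(1)}$. For a function $F$ of $n$ and the random data,
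define
\[
\langle F\rangle=\EE\,\frac Ex
\sum_{\substack{n\sim x,\ n\equiv n_0\,(E_0)\\E_i\mid n+h_i\ (1\le i\le k)}}F .
\]
If the $g_i$ are pairwise coprime, then $n$ runs through one class modulo $E$.
Otherwise the sum is empty.

Put $q_0=(n+h_0)/c_0+1$. For $\iota=(\eps,s)\in\{0,1\}^K\times\{1,\ldots,J\}$ put
\[
d_{i,\iota}=2g_i\ell_{i,s}\prod_{t\le K}r_{i,t,\eps_t},\qquad
p_{i,\iota}=d_{i,\iota}+1,\qquad q_{i,\iota}=\frac{n+h_i}{c_id_{i,\iota}}+1 .
\]
The numbers $q_0,p_{i,\iota},q_{i,\iota}$ are odd integers, and by \eqref{local}
they are free of primes up to $w$. Define
\[
Z_i=\frac1{2^KJ}\sum_\iota\vartheta(p_{i,\iota})\vartheta(q_{i,\iota}),\qquad
Z_i^*=\frac1{2^KJ}\sum_\iota\vartheta(p_{i,\iota})\Lambda_z(q_{i,\iota}).
\]
If $\vartheta(q_0)Z_1\cdots Z_k>0$, then \eqref{rep} has a solution.

\subsection{Three sieve estimates}

\begin{lem}\label{second}
For every $I\subseteq\{1,\ldots,k\}$,
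\[
\Big\langle\vartheta(q_0)\prod_{i\in I}(Z_i+Z_i^*)^2\Big\rangle\ll(\log L)^{O(1)}.
\]
\end{lem}

\begin{proof}
Expand the squares, so that each $i\in I$ has two indices $\iota,\iota'$. On a
class $n=n_1+Eu$, the numbers $q_0$ and $q_{i,\iota}$ are linear polynomials in
$u$. They are pairwise nonproportional, because the $d_{i,\iota}$ are distinct
for each $i$ and lie in $[G^i,P^2G^i]$. Apply Lemma \ref{upper} to the sum over
$u$. Then apply it to the average over each $g_i$, with the polynomials
$g_i,p_{i,\iota},p_{i,\iota'}$. This gives $(\log L)^{O(1)}$, times a factor
$O(L^2)$ for each $i$ with $\iota=\iota'$. The proportion of pairs with
$\iota=\iota'$ is at most $2^{-K}\le L^{-2}$.
\end{proof}

\begin{lem}\label{first}
We have $\langle\vartheta(q_0)Z_1^*\cdots Z_k^*\rangle\gg1$.
\end{lem}

\begin{proof}
Fix all the marks. Fix also an index $\iota$ for each $i$, and drop it from the
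notation. Write $d_i=b_ig_i$, so that $b_i\le P^2$. Call $g_i$ \emph{suitable}
if $p_i$ is prime and, for every $j\ne i$, no mark of index $j$ divides
$c_id_i+h_i-h_j$.

The primes $b_ig+1$ with $g\sim G^i$ and $g\equiv g_i^0\pmod{E_0}$ lie in a
reduced class modulo $b_iE_0$. By Lemma \ref{good}(a) they number
$\gg G^i/\log G$. For $w<r\le z$ we remove the class $g\equiv0\pmod r$, and one
more class if $r$ is a mark of another index. Each class has relative density at
most $1/(r-1)$, and the reciprocals of the marks have sum $o(1)$. Apply the
fundamental lemma with a large constant $s$. All moduli are at most $P^{O(1)}$,
so Lemma \ref{good}(a) controls the remainders, and $\gg G^i/(\log G\log z)$
values of $g$ survive. Only $O(G^i/z)$ of them fail to be squarefree.

Two of the $g_i$ have a common factor with probability $O(L^2/z)$. Hence, with
probability $\gg(\log G)^{-k}$, the $g_i$ are suitable and pairwise coprime. In
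that event $\prod_i\vartheta(p_i)\ge(\log G)^k$.

For such $g_i$, the number $q_0$ runs through a reduced class modulo $E/c_0$. We
sift its prime values by the conditions $r\mid q_1\cdots q_k$, for $w<r\le z$.
If $r$ is not a mark, this removes a proportion at most $k/(r-1)$. If $r$ is a
mark of index $j$, then $r\nmid q_i$ for $i\ne j$ by suitability. Moreover
$q_j\equiv1\pmod r$ if $r\nmid d_j$, while if $r\mid d_j$ then $r\mid q_j$ on
just one class of $n$ modulo $Er$. So the fundamental lemma, with a large
constant $s$, has main term $\gg x/(EL(\log z)^k)$. With the weights
$\vartheta(q_0)\prod_i\vartheta(p_i)\Lambda_z(q_i)$, the main terms contribute
$\gg1$.

The remainders have moduli $q=Ed/c_0$ with $d\le z^s$. Each $q$ arises from at
most $\tau(q)^k$ tuples $(g_1,\ldots,g_k,d)$. The product of $E$ and the
probability of $(g_1,\ldots,g_k)$ is at most $P^{O(J)}$. By Lemma \ref{good}(a),
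the remainders contribute $\ll P^{O(J)}\exp(-L^{1/6})=o(1)$.
\end{proof}

\begin{lem}\label{extra}
Let $\mathcal N$ be the set of $n$ such that $n+h\in\cV$ for some $h\notin\cH$
with $|h|\le B$. Then $\langle\vartheta(q_0)\one_{\mathcal N}\rangle\ll L^{-1/2}$.
\end{lem}

\begin{proof}
Fix $h$ and the random data, and suppose that $n+h=\phi(m)$. Since
$2^{w+1}\nmid n+h$, the number $m$ has at most $w+1$ distinct prime factors. So
some prime power $q^a\,\|\,m$ has $\phi(q^a)\ge x^\eta$, where $\eta=1/(w+2)$.
The case $a\ge2$ accounts for $O(x^{1-\eta/3})$ values of $n$, which is
negligible.

If $a=1$, then $n+h=d(q-1)$ with $d=\phi(m/q)\le3x^{1-\eta}$. As $m/q$ has at
most $w$ distinct prime factors, the possible $d$ satisfy
$\sum1/d\ll(\log L)^w$. No prime factor of $E_1\cdots E_k$ divides $n+h$. So for
given $d$, the number $n$ lies in one class modulo $[d,E]\ge dE/E_0$. On this
class $q$ and $q_0$ are linear polynomials. If they are proportional, then
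$dq=c_0q_0$, and for large primes $q,q_0$ this forces $q=q_0$, $d=c_0$ and
$h=h_0$. Otherwise Lemma \ref{upper} shows that both are prime for
$O(x(\log L)^2/(dEL^2))$ values of $n$. Now sum over $d$.
\end{proof}

\subsection{The variance}

\begin{lem}\label{var}
For $1\le i\le k$ we have
$\langle\vartheta(q_0)(Z_i-Z_i^*)^2\rangle\ll(\log L)^{O(1)}/J$.
\end{lem}

\begin{proof}
We drop the subscript $i$ from $d_{i,\iota},p_{i,\iota},q_{i,\iota}$. Let
$z_0=x^{1/(\log L)^2}$, and let $\lambda^+$ be the upper sieve weights of level
$x^{1/50}$ for the primes in $(w,z_0]$. Put $\nu=\sum_{e\mid q_0}\lambda_e^+$,
so that $\vartheta(q_0)\le2L\nu$. It is enough to bound the average, over
$\iota=(\eps,s)$ and $\iota'=(\eps',s')$, of
\[
\Gamma=L\big\langle\nu\,\vartheta(p_\iota)f(q_\iota)\,
\vartheta(p_{\iota'})f(q_{\iota'})\big\rangle .
\]

By the fundamental lemma, replacing $\nu$ by the indicator that $q_0$ is free of
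primes up to $z_0$ changes $\Gamma$ by $o(1)$. So $\Gamma\ll L^5$ always. The
proof of Lemma \ref{second} gives $\Gamma\ll(\log L)^{O(1)}$ when
$\iota\ne\iota'$. The proportion of pairs in which $\eps,\eps'$ differ in fewer
than $K/4$ places is at most $\exp(-K/8)$, and the proportion with $s=s'$ is
$1/J$. Both kinds of pair are therefore acceptable. For each remaining pair we
show that $\Gamma\ll y^{-cK}$, with $c>0$ absolute.

\emph{Separating the variables.} Write
$E_i=g_iF_1F_2\cdot a\ell\cdot a'\ell'$, where $\ell=\ell_{i,s'}$ and
$\ell'=\ell_{i,s}$. Here $F_1$ is the product of the marks of index $i$ that
divide both $d_\iota$ and $d_{\iota'}$, and $F_2$ is the product of those that
divide neither. The marks in $a\ell$ divide only $d_{\iota'}$, and those in
$a'\ell'$ divide only $d_\iota$. All these factors are independent. With
$n+h_i=2c_iE_iu$ we have
\begin{align*}
q_\iota&=a\ell F_2u+1,& p_{\iota'}&=2g_iF_1a\ell+1,\\
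q_{\iota'}&=a'\ell'F_2u+1,& p_\iota&=2g_iF_1a'\ell'+1 .
\end{align*}

Put $b_0=h_i-h_0-c_0$, and $b_j=h_i-h_j$ for $j\ne0,i$. These $k$ numbers form a
set $\cC$. They are distinct and nonzero modulo every prime $r>w$. The weight
$\nu$ and the data of the other indices enter $\Gamma$ only through $W(n+h_i)$,
where
\[
W(m)=\Big(\sum_{e_0\mid m-b_0}\lambda^+_{e_0}\Big)
\prod_{j\ne0,i}\EE\big(E_j\one_{E_j\mid m-b_j}\big).
\]

Fix $g_i$ and $F_1$. Let $E^*=g_iy^{2K}z^J$ and $X=2\cdot8^Kx/E^*$. Then
$8^{-K}E^*\le E_i\le E^*$ and $u\le X$. The condition $n\equiv n_0\pmod{E_0}$
involves only $u$. We remove the condition $n\sim x$ by \cite[Lemma 13.11]{IK},
which writes its indicator as $\int\varphi(t)(n+h_i)^{\sqrt{-1}\,t}\,dt$ with
$\int|\varphi|\ll L$. It follows that $\Gamma\ll y^{o(K)}\sup|\Sigma(W)|$, where
\begin{multline*}
\Sigma(W)=\EE\ \beta(F_2,u)\,\alpha(a,\ell)f(a\ell F_2u+1)\\
\times\alpha'(a',\ell')f(a'\ell'F_2u+1)\,W(2c_iE_iu).
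\end{multline*}
Here $u$ is a uniformly random integer in $[1,X]$. The supremum is over $g_i$,
$F_1$, and functions $\alpha,\alpha',\beta$ bounded by 1.

\emph{Expanding the weight.} Only pairwise coprime $e_0$ and $E_j$ contribute to
$W$. For these, write $r\one_{r\mid m-b}=1+(r\one_{r\mid m-b}-1)$ at each prime
$r$ dividing $e_0\prod E_j$, and multiply out. We obtain
\[
W=\sum_{e,b}\lambda_{e,b}\psi_{e,b},\qquad
\psi_{e,b}(m)=\prod_{r\mid e}\big(r\one_{r\mid m-b(r)}-1\big).
\]
Here $e\le x^{1/40}$ is squarefree and free of primes up to $w$, and $b$ maps
the primes of $e$ to $\cC$. Let $e^{(j)}$ be the product of the $r\mid e$ with
$b(r)=b_j$. A given prime $r$ is drawn as a mark with probability at most
$r^{-19/20}$, and $\PP(d\mid g_j)\ll L/d$. Hence
\begin{equation}\label{coef}
|\lambda_{e,b}|\le\sum_{e^{(0)}\mid e_0}\frac{|\lambda^+_{e_0}|}{e_0}
\prod_{j\ne0,i}\PP(e^{(j)}\mid E_j)\ll L^ke^{-19/20}.
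\end{equation}
In particular $\sum_b|\lambda_{e,b}|\ll L^k$. Let $R=y^{K/200}$, and write
$W=W^\sharp+W^\flat$, where $W^\sharp$ consists of the terms with $e\le R$.

\emph{Small moduli.} The function $\psi_{e,b}$ has period $e$ and size at most
$e$. Splitting $a\ell$ into classes modulo $e$ gives
\begin{gather*}
\Sigma(W^\sharp)\ll L^{O(1)}R^3\sup_\alpha\EE|U(F_2u)|,\\
U(v)=\EE_{a,\ell}\,\alpha(a,\ell)f(a\ell v+1).
\end{gather*}
Let $X^*=X\max F_2$, which lies in $[x^{0.99},x]$. The number $a$ is a product
of $t\ge K/4$ distinct primes up to $y$. Each value of $(a,\ell)$ has
probability at most $y^{-t+o(K)}/P$. Proposition \ref{ms}, applied to dyadic
ranges of $a$, yields
\[
\sum_{v\le X^*}|U(v)|^2\ll X^*y^{-K/16+o(K)} .
\]
If $F_2'$ is an independent copy of $F_2$, then for some constant $C$,
\[
\sum_v\PP(F_2u=v)^2\ll\EE\frac{\gcd(F_2,F'_2)}{X\max(F_2,F'_2)}
\le\frac{4^K(CK\log y)^KL^J}{X^*}=\frac{y^{o(K)}}{X^*}.
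\]
By Cauchy's inequality, $\Sigma(W^\sharp)\ll R^3y^{-K/32+o(K)}\ll y^{-K/100}$.

\emph{Large moduli.} Fix every variable except $\ell,\ell',u$, and write
$2c_iE_i=D\ell\ell'$. Apart from $W^\flat$, each factor in $\Sigma(W^\flat)$ is
independent of $\ell$ or of $\ell'$. Two applications of Cauchy's inequality give
\begin{equation}\label{box}
|\Sigma(W^\flat)|^4\ll L^8\max_D\ \EE\prod_{j=1}^4W^\flat(Ds_ju).
\end{equation}
Here $s_1,\ldots,s_4$ are $\ell_1\ell'_1,\ell_1\ell'_2,\ell_2\ell'_1,\ell_2\ell'_2$,
where $\ell_1,\ell_2$ and $\ell'_1,\ell'_2$ are independent copies of $\ell$ and
of $\ell'$.

Any value of $E_j$, multiplied by its probability, is at most $P^{o(1)}$. Also
$W^\sharp\ll L^kR^2$. So $W^\flat(m)\ll P^{o(1)}\prod_{b\in\cC}\tau(m-b)$. By
\eqref{div} and H\"older's inequality, the cases $\ell_1=\ell_2$ and
$\ell'_1=\ell'_2$ contribute $P^{-1+o(1)}$ to \eqref{box}. In all other cases
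\[
\Delta=\prod_{j<j'}\ \prod_{b,b'\in\cC}|bs_j-b's_{j'}|\ne0 .
\]

Expand the four factors $W^\flat$, with moduli $e_1,\ldots,e_4>R$. Each product
of four functions $\psi$ has size and period at most $e_1e_2e_3e_4$. So we may
replace its average over $u\le X$ by its mean over a period, with total error
$O(x^{-1/2})$. This mean is a product over primes. Suppose that $r$ divides
exactly $t\ge1$ of $e_1,\ldots,e_4$. Its factor is always $O(r^{t-1})$. If
$r\nmid D\Delta s_1s_4$, then the $t$ congruences select distinct classes of
$u$, and the factor is $(-1)^t(1-t)$, which vanishes for $t=1$.

Insert the factor $(e_1/R)^{1/4}\ge1$ and use \eqref{coef}. The sum of the
absolute values of the means is
\[
\ll L^{O(1)}R^{-1/4}\prod_r\big(1+O(r^{-3/2})\big)
\prod_{r\mid D\Delta s_1s_4}\big(1+O(r^{-1/2})\big).
\]
We have $\sum_{r\mid Ds_1s_4}r^{-1/2}\ll1+Ky^{-1/2}+LP^{-1/2}\ll1$. So this
bound is $O(L^{O(1)}R^{-1/4}\tau(\Delta))$.

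Apart from a possible prime factor common to $s_j$ and $s_{j'}$, each factor of
$\Delta$ is of one of two kinds. Either it is $O(P)$ and takes each value with
probability $O(L/P)$, or it is $O(P^2)$ and takes each value with probability
$O(L^2/P^2)$. By H\"older's inequality, the average of $\tau(\Delta)$ is at most
$L^{O(1)}$. Therefore $\Sigma(W^\flat)\ll L^{O(1)}R^{-1/16}$, and
$\Gamma\ll y^{-cK}$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have
\[
Z_1\cdots Z_k-Z_1^*\cdots Z_k^*
=\sum_i(Z_i-Z_i^*)\prod_{j<i}Z_j\prod_{j>i}Z_j^* .
\]
By Cauchy's inequality and Lemmas \ref{second} and \ref{var},
\[
\big\langle\vartheta(q_0)(Z_1\cdots Z_k-Z_1^*\cdots Z_k^*)\big\rangle
\ll(\log L)^{O(1)}J^{-1/2}=o(1).
\]
In the same way, Lemmas \ref{second} and \ref{extra} give
$\langle\vartheta(q_0)Z_1\cdots Z_k\one_{\mathcal N}\rangle=o(1)$. With Lemma
\ref{first}, this shows that
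\[
\big\langle\vartheta(q_0)Z_1\cdots Z_k\,\one_{n\notin\mathcal N}\big\rangle\gg1 .
\]
A single $n$ contributes at most $x^{-1+o(1)}$. So there are $x^{1-o(1)}$
integers $n\sim x$ outside $\mathcal N$ for which \eqref{rep} is soluble. They
are all congruent to $n_0$ modulo $E_0$, and so are multiples of 24.
\end{proof}

\textbf{Remarks.} A totient that is $2\bmod4$ equals $\phi(p^a)$ for an odd
prime $p$, and only $O(\sqrt x)$ such numbers up to $x$ have $a\ge2$. Hence
Theorem \ref{main} is false if the exceptional element is 2 or 14 modulo 24. For
the same reason, its conclusion for a set with two elements $h,h'\equiv2\pmod4$
would give infinitely many pairs of primes differing by $|h-h'|$.

The remaining case is that of two or more exceptional elements, some of them in
$20\bmod24$. For primes $p,q>3$, the product $(p-1)(q-1)$ is never $2\bmod3$. It
follows that, apart from at most $x^{1/2+o(1)}$ of them, the totients up to $x$
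in this class have the form $c(q-1)$ with $q$ prime, where $c=2$ or
$c=\phi(p^a)$ with $a\ge2$. These multipliers are so sparse that there are only
$O(x/\log x)$ such totients, and our construction cannot handle two of them at
once. Whether $\cV$ contains arbitrarily long runs of consecutive multiples of
4, and whether $H_m\sim4m$, are left open.

\end{document}
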